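# P=W conjectures for singular character varieties and their resolutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the P=W conjecture for symplectic resolutions of character varieties, for every connected reductive group and every genus. It follows from an identity that requires no symplectic resolution. The singular cohomology of a character variety, of its smooth locus, or of its functorial resolution has a perverse and a weight filtration on both the Betti and the Dolbeault side. These four filtrations split simultaneously, and their indices satisfy one linear relation. We also show that one inclusion of the P=W conjecture always holds for the singular character variety itself.

## 1. Introduction

Fix a compact Riemann surface $X$ of genus $g\ge1$, with fundamental group $\pi$, and a connected complex reductive group $G$. Non-abelian Hodge theory [Si94] gives a homeomorphism
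$$\Psi\colon M_{\rm Dol}\to M_{\rm B}=\operatorname{Hom}(\pi,G)/\!/G$$
from the **Dolbeault** space of semistable $G$-Higgs bundles with vanishing rational Chern classes to the **Betti** space. We restrict to one connected component, with its reduced structure. We write $M$ for the common topological space, $d$ for its complex dimension, and $\chi\colon M_{\rm Dol}\to A$ for the Hitchin map.

Let $P$ be the perverse filtration of $\chi$, and $W$ the Betti weight filtration. We say that **P=W** holds if $P_p=W_{2p}=W_{2p+1}$ for all $p$. De Cataldo, Hausel and Migliorini [dCHM] conjectured this for the smooth twisted moduli spaces. It is known for $\mathrm{GL}_n$ [MS, HMMS], and [OA] treats the remaining ranks for $\mathrm{SL}_n$. Su [Su] proves it, in intersection cohomology, for all $G$ on punctured curves with generic monodromy. These results exclude strictly semistable objects.

For the untwisted spaces there are three versions of the problem. The second goes back to [dCM].

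**Conjecture 1.1** ([FM, Conjectures 1.2, 1.3, 1.5]). *P=W holds for $H^*(M)$, for $IH^*(M)$, and for the cohomology of a symplectic resolution of $M$.*

Felisetti and Mauri [FM] proved all three for $\mathrm{GL}_n$ and $\mathrm{SL}_n$ when $g=1$ or $(g,n)=(2,2)$. Outside that range, Mauri [Ma, Theorem 1.1] found that $H^*(M_{\rm Dol})$ need not be pure, and that P=W can fail for resolutions. We show that impurity and the failure of perversity over $M$ account exactly for the difference between $P$ and $W$.

We work with **models** $f\colon Y\to M$ (Definition 3.2). A model is a pair of varieties $Y_{\rm Dol}\to M_{\rm Dol}$ and $Y_{\rm B}\to M_{\rm B}$, joined by an equisingular family that identifies their cohomology. Examples are $M$, its smooth locus, its singular locus and its functorial resolution. Writing $\tau$ for perverse truncation, we have four filtrations on $H^k(Y,\mathbb Q)$:
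$$P_p=\operatorname{Im}H^k(A,\tau_{\le p+d/2}R(\chi f)_*\mathbb Q),\qquad W_w=W_wH^k(Y_{\rm B}),$$
$$P'_{p'}=\operatorname{Im}H^k(M,\tau_{\le p'+d}Rf_*\mathbb Q),\qquad W'_{w'}=W_{k+w'}H^k(Y_{\rm Dol}).$$
The second line is the first with the two sides exchanged: the affine variety $M_{\rm B}$ replaces the Hitchin base.

**Main theorem.** *Let $G$ be connected reductive, let $g\ge1$, and let $Y$ be a model.*

1. *There is a decomposition $H^k(Y,\mathbb Q)=\bigoplus H_{p,w,p',w'}$ that splits $P,W,P',W'$ at once. Its non-zero summands satisfy*
$$\boxed{\,w-2p=w'-p'.\,}$$
*In particular, P=W holds on $H^k(Y)$ if and only if $P'=W'$.*
2. *If $f$ is a resolution, then P=W holds on $H^*(Y)$ if and only if $f$ is semismall. Every projective symplectic resolution of $M_{\rm B}$ belongs to a model and satisfies P=W.*
3. *On $H^*(M)$ one has $W_{2p+1}\subseteq P_p$ for all $p$.*

*Proof of the Main theorem.* The three parts are Theorems 7.2, 7.3 and 7.5. They rest on a grading of $R\chi_*K$ by Betti weights, for complexes $K$ of mixed Hodge modules (Theorem 5.1), and on its computation for pure $K$ (Theorem 6.2). ∎

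**Scope.** Part 2 settles the third case of Conjecture 1.1. The intersection cohomology case is obtained along the way (Corollary 6.3). For $H^*(M)$ we do not assert the reverse inclusion in part 3. Part 1 gives the exact criterion for it, and determines $W$ on $\operatorname{Gr}^{P'}$ from Dolbeault data alone.

**Sources of the method.** Transporting resolutions through the Hodge moduli space is an idea of [FM]. The link between valuations and limits of harmonic maps comes from [DDW, Pa, KNPS]. The freeness argument in §6 is a variant of Ngô's [Ng], and uses the group scheme of [dCFFM]. No known case of P=W is used.

### 1.1 Outline of the paper

- Section 2 collects tools, and Section 3 lifts $\Psi^*$ to models.
- Section 4 shows that at infinity the Hitchin map depends only on absolute values of regular functions.
- Section 5 uses this to define Betti weights locally on the Hitchin base.
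- Sections 6 and 7 treat pure and mixed coefficients respectively.

## 2. Preliminaries

### 2.1 Mixed Hodge modules

We use Saito's theory [Sa88, Sa90], including the decomposition theorem, relative hard Lefschetz and the polarisation of primitive parts. Diagrams and their limits are formed in the $\infty$-categorical enhancement of [Tu].

The weight filtration of a real mixed Hodge structure has a functorial real splitting, compatible with tensor products [CKS, Proposition 2.20]. We call it the **Deligne splitting**.

A constructible complex $F$ on an affine cone is **conic** if its cohomology sheaves are locally constant on $\mathbb R_{>0}$-orbits. Its cohomology then equals its stalk at the vertex, and also its cohomology on the unit ball. If $F$ is conic and pure of weight $w$, then $H^j(F)$ is pure of weight $w+j$. Indeed, direct image does not lower weights, and restriction does not raise them.

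### 2.2 The theta class

Fix $G\subset\mathrm{GL}_n$. The map $M\to M(\mathrm{GL}_n)$ is finite in both algebraic structures [Si94, §9], and so is the map of Hitchin bases. Without changing $P$, we may therefore take
$$\chi=(\operatorname{tr}\phi^k)_{k\le n}\colon M\to A=\bigoplus_{k=1}^nH^0(X,K_X^k).$$
The group $\mathbb G_m$ acts with weight $k$ on the $k$-th summand. Put $\|a\|=\max|a_k|^{1/k}$ and $\mathbb B=\{\|a\|<1\}$.

**Lemma 2.1.** *There is a $\chi$-ample class $\eta\in H^2(M,\mathbb Q)$ that has Hodge type $(2,2)$ on $M_{\rm B}$.*

*Proof.* We may take $G=\mathrm{GL}_n$. Let $\mathcal L$ be a line bundle of degree $g-1$, and consider $\Theta=\det R\Gamma(X,\mathcal E\otimes\mathcal L)^{-1}$. The stable summands of a polystable $\lambda$-connection $\mathcal E$ have degree zero, so its automorphisms act trivially on $\Theta$. Hence $\Theta$ descends to the Hodge moduli space. It is $\chi$-ample on $M_{\rm Dol}$ [Fa].

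Put $\eta=c_1(\Theta)$. By Grothendieck–Riemann–Roch on the de Rham side, $\eta$ pulls back to $-\int_X\operatorname{ch}_2(\mathcal E)$ on the stack of local systems. This class lies in $F^2\cap W_4$ by [She]. The pullback is injective on $H^2$, because the direct image of $\mathbb Q$ from the stack has stalks $H^*(B\mathrm{Stab})$, which vanish in degree one. We conclude by strictness. ∎

**Lemma 2.2.** *Let $Z\subset M$ be closed, of dimension $e$, and algebraic in both structures. Then the fibres of $\chi|_Z$ have dimension at most $e/2$.*

*Proof.* A fibre of dimension $r$ forces $\eta^r\neq0$ in $H^{2r}(Z)$. Since $Z_{\rm B}$ is affine, $2r\le e$. ∎

## 3. Lifting the correspondence to models

### 3.1 The isosingular stratification

Let $\lambda\colon M_{\rm Hod}\to\mathbb A^1$ be the Hodge moduli space. Its fibre over $0$ is $M_{\rm Dol}$, and its fibre over $1$ is analytically $M_{\rm B}$. We use three results from [Si94, §10] and [Si97, §§4, 9].

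- The preferred sections give a homeomorphism $M_{\rm Hod}\simeq M\times\mathbb C$. It induces $\Psi$ and preserves stabilisers.
- The map $\lambda$ is locally analytically trivial.
- At a point with stabiliser $H\subset G$, a fibre of $\lambda$ has the germ of the cone $N=\mu^{-1}(0)/\!/H$. Here $\mu$ is the moment map of the symplectic $H$-module $V$ of first order deformations.

An Euler characteristic count gives $V\simeq\mathfrak h^{2}\oplus\mathfrak g^{2g-2}$. An invariant symplectic form on $V$ is unique up to automorphism. So the germ depends only on $H$.

The **strata** of a reduced complex space are the connected components of the loci on which the germ has a fixed isomorphism type. They are submanifolds, and the space is locally a product along each of them [Ep]. By the facts above, $M_{\rm Dol}$ and $M_{\rm B}$ have the same strata. These are unions of components of orbit type loci, so they are finite in number and algebraic in both structures. Each preferred section lies in one stratum of $M_{\rm Hod}$, and $\lambda$ is a submersion on strata.

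**Lemma 3.1.** *The strata of $M$ have even dimension. Let $K=IC_Z(L)$ be pure of weight $w$, where $L$ has finite monodromy on a stratum with closure $Z$. Then $\mathcal H^j(K)_x$ is pure of weight $w+j$, and vanishes for odd $j$.*

*Proof.* On a finite cover, $L$ becomes a constant variation, so we may assume that it has type $(0,0)$. The statement is analytically local, so we replace $(M,x)$ by the cone $N$. The stalk is then $H^j(N,K)$, which is pure by §2.1.

By Kempf–Ness, $N$ is the hyperkähler quotient of $V$ by a maximal compact subgroup of $H$. The unit quaternions act on it and preserve stabilisers. By the symplectic slice theorem [May], they therefore preserve strata.

The quaternion $\mathbf j$ acts antiholomorphically, and is isotopic to the identity. It preserves the orientation of each stratum, so the strata have even dimension. It also acts trivially on $H^j(N,K)$ while exchanging the Hodge types $(a,b)$ and $(b,a)$. So $\dim Z+j$ is even whenever this group is non-zero. ∎

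This is a singular analogue of the vanishing of odd Betti numbers in [GS].

### 3.2 Models

**Definition 3.2.** A **model** consists of:

- projective morphisms $\overline Y_{\rm Hod}\to M_{\rm Hod}$ and $\overline Y_{\rm B}\to M_{\rm B}$;
- Zariski open subsets $Y_{\rm Hod}\subset\overline Y_{\rm Hod}$ and $Y_{\rm B}\subset\overline Y_{\rm B}$;
- an analytic isomorphism, over $M_{\rm B}$, between the Betti pair and the fibre of the Hodge pair at $\lambda=1$.

We require the Hodge pair to be locally trivial along strata. That is, every point of $M_{\rm Hod}$ has a neighbourhood $U\times D$, with $D$ a neighbourhood of the point in its stratum, over which the pair is pulled back from $U$. We write $Y_{\rm Dol}$ for the fibre at $\lambda=0$.

The cohomology sheaves of $Rf_{\rm Hod*}\mathbb Q$ are locally constant along preferred sections. So this complex is pulled back from $M$ [KS, Proposition 2.7.8]. By local triviality, its formation commutes with restriction to fibres of $\lambda$. This identifies $Rf_{\rm Dol*}\mathbb Q$ with $Rf_{\rm B*}\mathbb Q$.

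Any topological trivialisation of $Y_{\rm Hod}\to\mathbb A^1$ induces the same identification on cohomology. For the resolutions of [FM, Theorem 3.8], it is therefore their map $\widetilde\Psi^*$.

Locally closed unions of strata are models. So is the functorial resolution, since it commutes with smooth morphisms and with analytification [FM, Lemma 3.5].

**Proposition 3.3.** *Every projective symplectic resolution $f_{\rm B}\colon Y_{\rm B}\to M_{\rm B}$ belongs to a model in which $Y_{\rm Dol}\to M_{\rm Dol}$ is a symplectic resolution.*

*Proof.* By [Shu], $M_{\rm B}$ is $\mathbb Q$-factorial with symplectic, hence canonical, singularities. So $Y_{\rm B}$ is the blow-up of an ideal $f_{\rm B*}\mathcal O(-\sum a_j\Delta_j)$, with $\Delta_j$ exceptional. The $\Delta_j$ have discrepancy zero, so they appear on the functorial resolution $r$. The ideal thus equals $r_*\mathcal O(-\sum a_j\Delta_j)$.

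The normalised exceptional divisor of $r$ is a model. Comparing $H^0$ shows that each $\Delta_j$ is the fibre of a unique exceptional prime divisor over $M_{\rm Hod}$. The same formula then defines an ideal on $M_{\rm Hod}$ that is locally trivial along strata. Its blow-up is the required model. Locally over $M$, the fibre $Y_{\rm Dol}$ is isomorphic to $Y_{\rm B}$, so it is smooth and crepant. ∎

For any model, $K=Rf_*\mathbb Q$ underlies a complex of mixed Hodge modules on $M_{\rm Dol}$ and another on $M_{\rm B}$.

**Proposition 3.4.**

1. *The two weight filtrations on ${}^{\mathfrak p}\mathcal H^i(K)$ agree. Their graded pieces are sums of intersection complexes of local systems with finite monodromy on strata.*
2. *$W'$ is a filtration of $H^k(Y_{\rm B})$ by mixed Hodge substructures.*

*Proof.* Run Deligne's construction [De, §6.2] with functorial log resolutions. It gives a proper hypercover $Y_\bullet\to Y$ and open embeddings $j_l\colon Y_l\subset\overline Y_l$. Each $\overline Y_l$ is smooth, with a projective map $\bar f_l$ to $M$, and the boundary has simple normal crossings. By functoriality, the whole diagram is locally trivial along strata.

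Filter $K$ by totalising the objects $R\bar f_{l*}\tau^{\rm std}_{\le u+l}Rj_{l*}\mathbb Q$, where $\tau^{\rm std}$ is the ordinary truncation. This filtration is finite in each cohomological degree. It exists in mixed Hodge modules on both sides, and $M_{\rm Hod}$ identifies the two underlying filtered complexes. Its $u$-th graded piece is
$$\bigoplus_l R\bar f_{l*}R^{u+l}j_{l*}\mathbb Q\,[-u-2l],$$
which is pure of weight $u$ on both sides. So it induces both weight filtrations on ${}^{\mathfrak p}\mathcal H^i(K)$.

The direct images of these pieces on $A$ are conic. By §2.1, the filtration induces $W'$ on $H^k(Y)$. This proves (2).

Finally, let $h$ be the map to $M$ from some $\overline Y_l$, or from an intersection of its boundary divisors. Over a stratum, $h$ is an analytic fibre bundle. So $R^jh_*\mathbb Q$ is there an integral, graded polarisable variation with flat Hodge filtration. Its weight graded pieces have finite monodromy. The same then holds for the local systems in the decomposition theorem for $h$. ∎

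## 4. The Hitchin map at infinity

In this section $G=\mathrm{GL}_n$. Embed $M_{\rm B}$ in affine space by trace functions $x=(x_1,\dots,x_r)$ that generate the $\mathbb Q$-algebra of all trace functions.

A **scaled sequence** consists of points $x^{(j)}\in M_{\rm B}$ and reals $R_j\to\infty$ such that
$$\xi(F)=\lim_j|F(x^{(j)})|^{1/R_j}$$
exists and is finite for all $F\in\mathbb Q[x]$. We call $\xi$ its **seminorm**. In particular, $\log^+|x^{(j)}|=O(R_j)$.

**Theorem 4.1.** *For a scaled sequence, $R_j^{-1}\cdot\chi(x^{(j)})$ converges in $A$. The limit $\chi^\infty(\xi)$ depends only on $\xi$.*

### 4.1 Harmonic maps

Let $\mathbb S=\mathrm{GL}_n(\mathbb C)/\mathrm U(n)$, with origin $o$. Let $\kappa(go,g'o)\in\mathbb R^n$ list the logarithms of the singular values of $g^{-1}g'$ in decreasing order. Its Euclidean norm is the distance.

For a tangent vector $v$, let $\kappa(v)$ be its ordered spectrum as a Hermitian endomorphism. This function is $1$-Lipschitz and invariant under parallel transport.

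A semisimple representation $\rho$ has an equivariant harmonic map $u\colon\widetilde X\to\mathbb S$, which minimises the energy $\int_X|du|^2$. Up to a universal constant, $du=\phi+\phi^*$.

**Lemma 4.2.** *There is a constant $c$, independent of $\rho$, with the following properties.*

1. *An equivariant $\ell$-Lipschitz map from a non-empty closed invariant subset of $\widetilde X$ to $\mathbb S$ has an equivariant $c\ell$-Lipschitz extension.*
2. *$\sup|du|\le c(1+\log^+|x|)$ and $\log^+|x|\le c(1+\|\chi(x)\|)$.*

*Proof.* For (1), use Whitney's extension with a partition of unity lifted from $X$. Replace averages by barycentres, which are $1$-Lipschitz for the Wasserstein distance [St].

For (2), consider the tuple formed by the images of the generators of $\pi$ and of their inverses. Conjugate it to have minimal norm. Minimal tuples form a closed cone that meets the null cone only at $0$. So this norm is bounded by a polynomial in $|x|$.

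Extending an orbit map by (1) bounds the energy by $c(1+\log^+|x|)^2$. The Bochner inequality bounds $\sup|du|^2$ by a multiple of the energy. This gives the first inequality.

For the second, let $\lambda_i$ be the eigenvalues of $\phi$. As in [Si92, Lemma 2.7], there are positive constants with
$$\Delta\log|\phi|^2\ge c_1\frac{|[\phi,\phi^*]|^2}{|\phi|^2}-c_2,\qquad |[\phi,\phi^*]|\ge c_3\Big(|\phi|^2-\sum|\lambda_i|^2\Big).$$
At a maximum of $|\phi|$, these give $|\phi|\le c(1+\|\chi(x)\|)$. Finally, $|\operatorname{tr}\rho(\gamma)|\le n\exp(c_\gamma\sup|du|)$. ∎

### 4.2 Transport of finite configurations

Take two scaled sequences with the same seminorm. Represent them by $(\rho_j,R_j)$ and $(\rho'_j,R'_j)$, with harmonic maps $u_j,u'_j$ that send a base point to $o$.

For decreasing vectors, write $a\prec b$ if the partial sums of $a$ are at most those of $b$ and the totals agree. Summation by parts then gives $\langle a,b-a\rangle\ge0$, so
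$$|b-a|^2\le|b|^2-|a|^2.\tag{4.1}$$

**Lemma 4.3.** *Let $\Lambda\subset\widetilde X$ be a finite union of $\pi$-orbits, and let $\mathcal U$ be a non-principal ultrafilter. There are $\rho'_j$-equivariant maps $v_j\colon\Lambda\to\mathbb S$ such that*
$$\lim_{\mathcal U}\frac{\kappa(v_j(y),v_j(z))}{R'_j}\prec\lim_{\mathcal U}\frac{\kappa(u_j(y),u_j(z))}{R_j}\qquad\text{whenever }\operatorname{dist}(y,z)\le1.$$

*Proof.* On complex sequences with $|z_j|\le e^{O(R_j)}$, put $|z|=\lim_{\mathcal U}|z_j|^{1/R_j}$. The quotient by $\{|z|=0\}$ is an algebraically closed non-archimedean field $\mathbb K$, with value group $\mathbb R_{>0}$. Define $\mathbb K'$ likewise. By Lemma 4.2, we obtain representations $\rho$ over $\mathbb K$ and $\rho'$ over $\mathbb K'$.

Equivariant lifts of the $u_j|_\Lambda$ give a $\rho$-equivariant map $g\colon\Lambda\to\mathrm{GL}_n(\mathbb K)$. Put
$$c_k(y,z)=\|\wedge^k(g(y)^{-1}g(z))\|,$$
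using the maximum norm of the entries. The logarithms of these numbers are the partial sums of the right-hand side in the lemma.

Call a representation over a valued field *good* if it has an equivariant map from $\Lambda$ whose corresponding norms are at most $c_k(y,z)$ whenever $\operatorname{dist}(y,z)\le1$. These are finitely many inequalities in finitely many unknowns. It suffices to show that $\rho'$ is good. Equality of the totals then follows by exchanging $y$ and $z$.

Goodness depends only on the semisimplification. To see this, put the representation in block triangular form. By the Iwasawa decomposition, we may take the matrices $g(y)$ block triangular too. Deleting their off-diagonal blocks increases none of the norms. Conversely, conjugates of a representation converge to its semisimplification, and the inequalities are open conditions over a non-archimedean field.

Since the seminorms agree, the traces of $\rho$ and $\rho'$ generate isometric subfields. Amalgamate $\mathbb K$ and $\mathbb K'$ over these subfields, in an algebraically closed real-valued field. There $\rho$ and $\rho'$ have the same character, so $\rho'$ is good. By model completeness of algebraically closed valued fields [Ro], it is already good over $\mathbb K'$. ∎

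### 4.3 Proof of Theorem 4.1

The rescaled Hitchin points are bounded, by Lemma 4.2. So it suffices to take two sequences as in §4.2 for which they converge, and to show that the limits agree.

Divide distances in $\mathbb S$ by $R_j$ for $\rho_j$-equivariant maps, and by $R'_j$ for $\rho'_j$-equivariant maps. Drop the index $j$. Then $u$ and $u'$ are uniformly Lipschitz. After passing to a subsequence and exchanging the roles, their energies satisfy $E\le E'$.

*Step 1: grids.* Cut $X$ into finitely many triangles, each inside a holomorphic chart. In each chart, take the square grid of mesh $\varepsilon$ translated by $b\in[0,\varepsilon)^2$. Keep the squares that lie in the triangle, at distance at least $\varepsilon$ from its boundary. They cover $X$ up to area $O(\varepsilon)$.

Let $\Gamma$ be the union of their sides, and let $\Lambda\subset\widetilde X$ be the preimage of their vertices. For an equivariant map $v$ on the preimage of $\Gamma$, with velocity $\dot v$, put
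$$\|h\|_\Gamma^2=\frac\varepsilon2\sum_{\square}\int_{\partial\square}|h|^2,\qquad E_\Gamma(v)=\|\kappa(\dot v)\|_\Gamma^2.$$
All maps below are uniformly Lipschitz on $\Lambda$. The implied constants do not depend on $j$, $b$ or $\varepsilon$.

For a $\rho$-equivariant map $v$, we have
$$E\le E_\Gamma(v)+O(\varepsilon).\tag{4.2}$$
Indeed, fill each square from its four vertices by geodesic interpolation, first horizontally and then vertically. By convexity of the distance, the energy on the square is at most half the sum of the squared side lengths. Extend to the rest of $\widetilde X$ by Lemma 4.2(1), which costs $O(\varepsilon)$.

*Step 2: convexity.* In a suitable parallel frame, each component of a Jacobi field $J$ on $\mathbb S$ satisfies $J''=\beta^2J$ for a constant $\beta\ge0$. So $|J(\frac12)|\le\frac12|J(0)+J(1)|$ in that frame. Apply this to the geodesic homotopy between two $\rho$-equivariant maps, and apply (4.2) to their midpoint map. We obtain
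$$\|\kappa(\dot v_0)-\kappa(\dot v_1)\|_\Gamma^2\le2E_\Gamma(v_0)+2E_\Gamma(v_1)-4E+O(\varepsilon).\tag{4.3}$$
Both (4.2) and (4.3) also hold for $\rho'$ and $E'$.

*Step 3: comparison.* Let $\bar u$ be the map that agrees with $u$ on $\Lambda$ and is geodesic on edges. Let $v$ be the map of Lemma 4.3, extended in the same way. It is uniformly Lipschitz on $\Lambda$ for $\mathcal U$-almost all $j$, because $\Lambda$ is $O(\varepsilon)$-dense. In the $\mathcal U$-limit,
$$E\le E'\le E_\Gamma(v)+O(\varepsilon),\qquad E_\Gamma(v)\le E_\Gamma(\bar u)\le E_\Gamma(u).$$

Put $D=E_\Gamma(u)-E+E_\Gamma(u')-E'$. Apply (4.3) to the pairs $(u,\bar u)$ and $(v,u')$, and apply (4.1) to $(v,\bar u)$. In the $\mathcal U$-limit this gives
$$\|\kappa(\dot u)-\kappa(\dot u')\|_\Gamma^2-cD\le O(\varepsilon),$$
for an absolute constant $c$. Since $\mathcal U$ is arbitrary, the same bound holds for $\limsup_j$.

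*Step 4: averaging.* The average of $D$ over $b$ is $O(\varepsilon)$. The integrands are uniformly bounded, so the reverse Fatou lemma applies. Letting $\varepsilon\to0$, we find that
$$\kappa(du(\partial))-\kappa(du'(\partial))\to0\quad\text{in }L^2,$$
where $\partial$ is the horizontal coordinate field.

The charts may be rotated by any angle $\theta$. So, for the rescaled Higgs fields,
$$\operatorname{tr}(e^{i\theta}\phi+e^{-i\theta}\phi^*)^k-\operatorname{tr}(e^{i\theta}\phi'+e^{-i\theta}\phi'^*)^k\to0\quad\text{in }L^1.$$
The $k$-th Fourier coefficient in $\theta$ is $\operatorname{tr}\phi^k-\operatorname{tr}\phi'^k$. So the two limits in $A$ agree. ∎

## 5. Betti weights over the Hitchin base

We return to arbitrary $G$. Let $\mathcal K\subset D^b\mathrm{MHM}(M_{\rm B})$ consist of the complexes whose cohomology sheaves are locally constant on strata. For $K\in\mathcal K$, put $\mathcal C(K)=R\chi_*K\otimes\mathbb R$. This complex is conic, since $\mathbb G_m$ preserves the strata of $M_{\rm Dol}$.

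Fix an algebraic Whitney stratification of $A$ over whose strata $\chi$ is topologically locally trivial, compatibly with the strata of $M$. Fix a compatible locally finite triangulation. Let $\Omega\supset\mathbb B$ be an open set that is a finite union of open simplices. An open subset of $\Omega$ is **polyhedral** if it is a union of open simplices.

**Theorem 5.1.** *There is a grading $\mathcal C(K)|_\Omega=\bigoplus_w\mathcal C_w(K)$, called the Betti weight. It is functorial in $K\in\mathcal K$, and compatible with shifts and with tensoring by constant Hodge structures. For polyhedral $U'\subset U$, it has the following properties.*

1. *The restriction $H^*(M_{\rm B},K)_{\mathbb R}\to H^*(\Omega,\mathcal C(K))$ is graded, for the Deligne splitting on the source.*
2. *For every morphism $K\otimes K'\to K''$, the cup product*
$$H^*(U,\mathcal C(K))\otimes H^*(U,U';\mathcal C(K'))\to H^*(U,U';\mathcal C(K''))$$
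*adds Betti weights.*
3. *If $\nu\colon Z\to M_{\rm B}$ is finite and $\nu_*\mathbb Q\in\mathcal K$, then $H^1(U,\mathcal C(\nu_*\mathbb Q))$ has Betti weights at most $2$.*
4. *For the dualising complex $\omega_M$, the group $H^0(U,U';\mathcal C(\omega_M))$ has Betti weight $0$.*

### 5.1 Algebraic approximation of Hitchin tubes

For $0<|t|<1$, put $\chi^+(x,t)=(-\log|t|)^{-1}\cdot\chi(x)$. Let $b_v\colon A\to[0,1]$ be the barycentric coordinates of the finitely many vertices of simplices in $\Omega$. Fix $\delta>0$ with $2\delta(\dim_{\mathbb R}A+1)<1$.

**Lemma 5.2.** *There is a variety $\mathcal X\to\mathbb A^1_t$ in which $\{t\ne0\}=M_{\rm B}\times\mathbb G_m$ is dense, with Zariski open subsets $V^0_v,V^1_v$ of the special fibre $\mathcal X_0$, such that the following holds. Let $l\in\{0,1\}$, and let $z_j\in M_{\rm B}\times\mathbb G_m$ satisfy $t(z_j)\to0$.*

- *(a) If $z_j$ converges to a point of $V^l_v$, then $b_v(\chi^+z_j)>l\delta$ for large $j$.*
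- *(b) If $b_v(\chi^+z_j)>(l+1)\delta$ for all $j$, then a subsequence converges to a point of $V^l_v$.*

*Proof.* Complete the traces $x$ to affine coordinates $y$ on $M_{\rm B}$. By Lemma 4.2 and the finiteness of $M_{\rm B}\to M_{\rm B}(\mathrm{GL}_n)$, there is an integer $m$ such that $t^my\to0$ along every sequence as in (b).

Let $\Xi$ be the set of seminorms $\xi$ of scaled sequences with all $\xi(x_i)\le e^m$. Give it the topology of pointwise convergence. A diagonal argument and Theorem 4.1 show that $\Xi$ is compact and that $\chi^\infty$ is continuous on it.

A *box* is a subset of $\Xi$ given by finitely many inequalities $\xi(F)<e^{\alpha/\beta}$ or $\xi(F)>e^{\alpha/\beta}$, where $\alpha$ and $\beta>0$ are integers. Cover the compact set $\{b_v\chi^\infty\ge(l+1)\delta\}$ by finitely many boxes. Choose them so small that the corresponding weak inequalities imply $b_v\chi^\infty>l\delta$.

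Take the closure of $\{(t^my,t)\}$ in affine space. Let $\mathcal X$ be the closure over it of the graph of all the functions $t^\alpha F^\beta$ that occur, viewed as maps to $\mathbb P^1$. A box defines an open subset of $\mathcal X_0$: impose $t^\alpha F^\beta\ne\infty$ for each upper bound, and $t^\alpha F^\beta\neq0$ for each lower bound. Let $V_v^l$ be the union of these subsets over the chosen boxes.

In both (a) and (b), we may pass to a scaled subsequence, with $R_j=-\log|t(z_j)|$, that converges in $\mathcal X$. In (a), its seminorm satisfies the weak inequalities of one of the boxes. In (b), it satisfies the strict ones, so the relevant functions tend to $0$ or $\infty$ as required. ∎

### 5.2 Proof of Theorem 5.1

Complexes on $\Omega$ that are constructible for the triangulation are equivalent to diagrams indexed by its simplices $\sigma$. The equivalence takes sections over open stars [KS, §8.1].

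Let $i$ and $j$ be the inclusions of $\mathcal X_0$ and of its complement. Put $\mathcal N(K)=i^*j_*(K\boxtimes\mathbb Q)$ and $V^l_\sigma=\bigcap_{v\in\sigma}V_v^l$. Consider the diagrams
$$\mathcal D^l(\sigma)=R\Gamma(V^l_\sigma,\mathcal N(K)),$$
$$\widetilde{\mathcal C}^{\,l}(\sigma)=\varinjlim_{\varepsilon\to0}R\Gamma\big(\{0<|t|<\varepsilon,\ b_v\chi^+>l\delta\text{ for }v\in\sigma\},K\boxtimes\mathbb Q\big).$$
The first is a diagram of complexes of mixed Hodge structures. Topologically, it is the colimit of the cohomology of punctured neighbourhoods of $V^l_\sigma$ in $\mathcal X$. So Lemma 5.2 gives $V_v^1\subset V_v^0$ and restriction maps
$$\widetilde{\mathcal C}^{\,0}\to\mathcal D^0\to\widetilde{\mathcal C}^{\,1}\to\mathcal D^1\to\widetilde{\mathcal C}^{\,2}.$$

Shrinking the stars to $\{b_v>l\delta\}$ does not change their cohomology. By conicity, the three diagrams $\widetilde{\mathcal C}^{\,l}$ are therefore compatibly isomorphic to
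$$\widetilde{\mathcal C}=R\chi_*K\otimes R\Gamma(S^1).$$
For every complex $T$ constructible for the triangulation, it follows that
$$\operatorname{Hom}(T,\widetilde{\mathcal C})=\operatorname{Im}\big(\operatorname{Hom}(T,\mathcal D^0)\to\operatorname{Hom}(T,\mathcal D^1)\big).$$
This is a mixed Hodge structure.

Cup product with $d\log t$ is a morphism of type $(1,1)$ on these groups. Its cokernel is $\operatorname{Hom}(T,R\chi_*K)$, and the quotient map is restriction to $t>0$. So $\operatorname{Hom}(T,R\chi_*K)$ has a mixed Hodge structure, natural in $T$ and $K$. By Yoneda's lemma, the Deligne splitting defines orthogonal idempotents of $\mathcal C(K)|_\Omega$. These give the grading.

Property (1) holds because the restriction factors through the global sections of $\mathcal D^0$.

Put $V(U)=\bigcup_{\sigma\subset U}V^0_\sigma$. By (a), the vertices $v$ for which $V^0_v$ contains a given point span a simplex. This defines a continuous map from $V(\Omega)$ to the poset of simplices, and $\mathcal D^0$ is the direct image of $\mathcal N(K)$. We thus have a surjection of mixed Hodge structures
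$$H^*(V(U),V(U');\mathcal N(K))\to H^*(U,U';R\chi_*K).$$
It is a restriction map, so it respects cup products. This proves (2).

For (3), it suffices to bound the weights of $H^b(V(U),\mathcal N(\nu_*\mathbb Q))$ by $2b$. A proper hypercover reduces this to the constant sheaf on a smooth total space whose special fibre has simple normal crossings. There $i^*R^ej_*\mathbb Q$ is a sum of sheaves $\mathbb Q(-e)$ on closed subvarieties. The bound follows, since $H^{b-e}$ of any variety has weights at most $2(b-e)$.

For (4), the Verdier dual of $\mathcal N(\omega_M)$ is $i^*j_*\mathbb Q(1)[1]$. So $H^1(V(U),V(U');\mathcal N(\omega_M))$ is dual to
$$H^0_c(V(U)\smallsetminus V(U'),i^*j_*\mathbb Q)(1).$$
Before the twist, this group embeds in a sum of degree zero stalks, so it has weight $0$. Hence the $H^1$ is pure of weight $2$. It has $H^0(U,U';R\chi_*\omega_M)\cdot d\log t$ as a subquotient, which proves (4). ∎

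## 6. P=W for pure coefficients

### 6.1 Torus actions near a Hitchin fibre

For $g\ge2$, we use the following part of the main theorem of [dCFFM]. There is a smooth commutative group scheme $\mathcal G$ with connected fibres over the Hitchin base of $G$, which acts on $M_{\rm Dol}$ with affine stabilisers. For each $r$, the closed locus where the abelian quotient of its fibre has dimension at most $r$ has dimension at most $r$.

We choose the stratification of $A$ in §5 to be compatible with the images of these loci. After choosing $\Omega$, we replace the triangulation by its barycentric subdivision. Then every component of the intersection of a stratum with $\Omega$ contains a vertex.

Let $Z^\circ$ be a stratum of $M$, with closure $Z$ of dimension $e$. A finite connected cover of $Z^\circ$ extends to a finite map $\nu\colon Z'\to Z$ with $Z'$ normal. The space $Z'$ is the same for both algebraic structures. Indeed, its points over $z$ are the local connected components of the cover near $z$.

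**Lemma 6.1.** *After enlarging the cover, the following holds. Let $a$ lie in a stratum of $A$ of dimension $s$, and put $F=(\chi\nu)^{-1}(a)$. Then $(\mathbb C^*)^{2s}$ acts holomorphically and fibrewise on $Z'_{\rm Dol}$ over a neighbourhood of $a$. Along each orbit map into $F$, the class $\eta$ pulls back to a non-degenerate form on $H_1((\mathbb C^*)^{2s},\mathbb Q)$.*

*Proof.* We may treat the connected components of $F$ separately.

Suppose that $g\ge2$. A component lies over one point $a'$ of the Hitchin base of $G$. The abelian quotient $J$ of $\mathcal G_{a'}$ has dimension at least $s$. A closed orbit in the component is an abelian variety isogenous to $J$, and $\eta$ is ample on it. So we can choose $\gamma_1,\dots,\gamma_{2s}\in H_1(\mathcal G_{a'},\mathbb Z)$ on whose span $\eta$ is non-degenerate. All orbit maps into the component are homotopic, so the choice of orbit does not matter.

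The exponential map of $\mathcal G$ is a local isomorphism. Hence each $\gamma_b$ extends to a local holomorphic section of its kernel, and $z\mapsto\exp(z\gamma_b)$ defines an action of $\mathbb C/\mathbb Z$. These actions commute and preserve $Z^\circ$. After replacing the $\gamma_b$ by multiples, they lift to the cover, and then to $Z'$ by normality.

Suppose that $g=1$. The direct sum map $M(\mathbb G_m)^n\to M(\mathrm{GL}_n)$ is finite and surjective. Let $Z''$ be the normalisation of a dominant component of its pullback to $Z'$.

An irreducible subvariety of the flat hyperkähler manifold $M(\mathbb G_m)^n$ that is algebraic in both structures is a translate of a subgroup [Si93, Theorem 3.1]. Its Dolbeault form is $J\times\mathbb C^{\dim J}$, with $J$ an abelian variety. In particular, it is smooth and has even dimension.

Branch loci are algebraic in both structures, so they cannot be divisors. By purity of the branch locus, $Z''$ is étale over $Z^\circ$ and over its image in $M(\mathbb G_m)^n$. We may therefore take $Z'_{\rm Dol}=Z''_{\rm Dol}=J\times\mathbb C^{e/2}$. If $F\neq\emptyset$, then $s\le\dim\chi(Z)=\dim J$. We conclude as before, using translations by $J$. ∎

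### 6.2 The weight computation

**Theorem 6.2.** *Let $K\in\mathcal K$ be a pure Hodge module of weight $w_0$ whose local systems have finite monodromy. Then ${}^{\mathfrak p}\mathcal H^h(\mathcal C(K))|_\Omega$ has Betti weight $w_0+2h$.*

*Proof.* A polarisable variation with finite monodromy is constant on a finite cover. So it suffices to treat $K=\nu_*IC_{Z'}$, with $w_0=e$ and $Z'$ as in Lemma 6.1. This is a pure Hodge module on both sides. The same topological pairing $K\otimes K\to\omega_M(-e)$ polarises both structures, up to sign.

Put $\mathcal C=\mathcal C(K)$. Let $a\in\Omega$ be a vertex lying in a stratum $S$ of dimension $s$, and let $F$ be the fibre of $Z'$ over $a$. Define
$$I_h=\mathcal H^{-s}({}^{\mathfrak p}\mathcal H^h\mathcal C)_a=\mathcal H^{h-s}(\tau_{\le h}\mathcal C)_a.$$
By the decomposition theorem, $I_h$ is the stalk of the summand with strict support $\overline S$, and it embeds in $H^{h-s}(F,IC_{Z'})$. It suffices to show that $I_h$ has Betti weight $e+2h$. Note that any morphism $\mathcal C\to\mathcal C[j]$ defined near $a$ maps $I_h$ to $I_{h+j}$.

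*Step 1: amplitude.* Apply Lemma 2.2 to the closure of each stratum, and use the support conditions for $IC_{Z'}$. We find that $H^j(F,IC_{Z'})=0$ for $j>0$, and that $H^0(F,IC_{Z'})$ is a quotient of $H^e_c(F\cap\nu^{-1}Z^\circ)$. The last group has Dolbeault type $(e/2,e/2)$, since $\dim F\le e/2$.

Relative hard Lefschetz gives $\eta^h\colon I_{-h}\simeq I_h$. So $I_h=0$ for $|h|>s$. Moreover, $I_{-s}$ is primitive and has a single Dolbeault Hodge type. Its polarisation is therefore a definite real form.

*Step 2: the extreme degrees.* Let $0\ne x\in I_{-s}$ be homogeneous of Betti weight $w$. By Lemma 2.1 and Theorem 5.1(1), (2), the element $\eta^sx\in I_s$ has Betti weight $w+4s$.

Let $U$ be the star of $a$. There is a graded surjection
$$H^{2s}(U,U\smallsetminus a;\mathcal C)\to H^s(i_a^!\,{}^{\mathfrak p}\mathcal H^s\mathcal C)\simeq I_s.$$
Lift $\eta^sx$ to a homogeneous element $y$. The trace of
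$$x\cup y\in H^0(U,U\smallsetminus a;\mathcal C(\omega_M(-e)))$$
is the polarisation of $x$ with itself, so it is non-zero. Theorem 5.1(2), (4) now gives $2w+4s=2e$. Hence $I_{\pm s}$ has Betti weight $e\pm2s$.

*Step 3: freeness.* The complex $IC_{Z'}$ is equivariant for the action of Lemma 6.1. Integration along the $2s$ circles gives morphisms $\iota_b\colon\mathcal C\to\mathcal C[-1]$ near $a$. They satisfy the Leibniz rule for cup product with $H^*(F)$.

The matrix $(\iota_b\iota_c\eta)$ is invertible over $H^0(F)$. So suitable combinations $\alpha_c\in H^1(F)$ of the classes $\iota_b\eta$ satisfy
$$\iota_b\alpha_c+\alpha_c\iota_b=\delta_{bc}\quad\text{on }I=\bigoplus_hI_h.$$
It follows that $\ker\alpha_1=\operatorname{im}\alpha_1$, and that the operators with indices $b,c\ge2$ descend to $I/\alpha_1I$. By induction, $\dim I=2^{2s}\dim I/(\alpha_1,\dots,\alpha_{2s})I$. Thus $I$ is free over the exterior algebra on the $\alpha_c$.

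Since $I$ lies in degrees $[-s,s]$, it is generated by $I_{-s}$. Also, every non-zero element of $I_h$ has a non-zero product in $I_s$ with $s-h$ of the $\alpha_c$.

*Step 4: conclusion.* The $\alpha_c$ have Betti weights at most $2$, by Theorem 5.1(3). Generation by $I_{-s}$ bounds the weights of $I_h$ above by $e+2h$. Multiplication into $I_s$ bounds them below by $e+2s-2(s-h)=e+2h$. ∎

Taking $K=IC_M$ and cohomology over $\mathbb B$ gives the following.

**Corollary 6.3.** *P=W holds on $IH^*(M)$.*

## 7. P=W conjectures for models

### 7.1 The four filtrations

Let $Y$ be a model, and put $K=Rf_*\mathbb Q$. For intervals $I,J\subset\mathbb Z$, write $\tau_I,\tau_J$ for the corresponding perverse truncations. The group
$$H_{J,I}=H^k(A,\tau_JR\chi_*\tau_IK)_{\mathbb R}=H^k(\mathbb B,\tau_J\mathcal C(\tau_IK))$$
has a Dolbeault mixed Hodge structure and a Betti grading.

Let $\mathcal A$ be the abelian category of real mixed Hodge structures with a grading of the underlying vector space. No compatibility between the two is required. Say that an object has **slopes in** a set $\Sigma$ if each of its simple constituents is pure of some Hodge weight $m$, lies in a single degree $w$, and has $w-m\in\Sigma$. This property passes to subquotients and extensions.

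**Lemma 7.1.** *$H_{J,I}$ has slopes in $\{2q-i-k: q\in J,\ i\in I\}$.*

*Proof.* By Proposition 3.4(1), the perverse and weight filtrations of $\tau_IK$ are common to both sides. They filter ${}^{\mathfrak p}\mathcal H^q(R\chi_*\tau_IK)$ by Dolbeault Hodge submodules that are Betti graded on $\Omega$. Each quotient is a subquotient of
$${}^{\mathfrak p}\mathcal H^{q-i}\big(R\chi_*\operatorname{Gr}^W_{w_0}{}^{\mathfrak p}\mathcal H^iK\big)$$
for some $i\in I$ and some $w_0$.

Such a quotient is conic and Dolbeault pure of weight $w_0+q-i$. It contributes to $H_{J,I}$ through its cohomology in degree $k-q$. By §2.1, that cohomology has Hodge weight $m=w_0+k-i$. By Theorem 6.2, its Betti weight is $w=w_0+2(q-i)$. So $w-m=2q-i-k$. ∎

**Theorem 7.2.** *The filtrations $P,W,P',W'$ on $H^k(Y,\mathbb Q)$ split simultaneously, and $w-2p=w'-p'$ on every non-zero summand.*

*Proof.* Work first over $\mathbb R$. The filtrations $P$ and $P'$ are filtrations in $\mathcal A$. Put $q=p+d/2$ and $i=p'+d$.

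The object $\operatorname{Gr}^P_p\operatorname{Gr}^{P'}_{p'}$ is a subquotient of the image of $H_{\mathbb Z,\le i}\to H_{\ge q,\mathbb Z}$. This map factors through $H_{\ge q,\le i}$, whose slopes are at least $2q-i-k$.

It is also a subquotient of the image of $H_{\le q,\mathbb Z}\to H_{\mathbb Z,\ge i}$. This map factors through $H_{\le q,\ge i}$, whose slopes are at most $2q-i-k$. So its only slope is $2q-i-k=2p-p'-k$.

By Proposition 3.4(2), $W'$ is a filtration in $\mathcal A$ too. Therefore
$$\operatorname{Gr}^{W'}_{w'}\operatorname{Gr}^P_p\operatorname{Gr}^{P'}_{p'}\quad\text{has Betti weight}\quad 2p-p'+w'.\tag{7.1}$$

The three filtrations $P,P',W'$ split simultaneously. Indeed, the Dolbeault Deligne splitting is compatible with $P$ and $P'$, and any two filtrations have a common splitting.

Put $N_{p,p',w'}=P_p\cap P'_{p'}\cap W'_{w'}$. In this space, choose a complement to
$$N_{p-1,p',w'}+N_{p,p'-1,w'}+N_{p,p',w'-1}.$$
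Any such choice splits the three filtrations. All these spaces are Betti graded, so we can choose graded complements. By (7.1), each complement has the single Betti weight $2p-p'+w'$. By Theorem 5.1(1), this decomposition also splits $W$.

Finally, choose rational complements in the same way for the four filtrations. They span, and the real splitting shows that their dimensions add up to $\dim H^k(Y)$. So they give a splitting over $\mathbb Q$. ∎

### 7.2 Resolutions

**Theorem 7.3.** *Let the model $f\colon Y\to M$ be a resolution. Then*
$$P_p=\sum_{w+p'\le2p}W_w\cap P'_{p'}.$$
*P=W holds on $H^*(Y)$ if and only if $f$ is semismall. In particular, it holds for every projective symplectic resolution of $M_{\rm B}$.*

*Proof.* The complex $R(\chi f)_*\mathbb Q$ is pure and conic. So $w'=0$ on every summand, and Theorem 7.2 reads $2p=w+p'$. This gives the formula. It also shows that P=W holds exactly when $P'$ is concentrated in degree zero.

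If $f$ is semismall, then $Rf_*\mathbb Q[d]$ is perverse, so this condition holds.

Otherwise, let $r>0$ be the defect of semismallness. Take a stratum $Z^\circ$ over which the fibres have dimension $c$, with $2c+\dim Z=d+r$. Then $IC_Z(R^{2c}f_*\mathbb Q|_{Z^\circ})$ is a summand of ${}^{\mathfrak p}\mathcal H^{d+r}(Rf_*\mathbb Q)$. Its local system is the permutation system on the top-dimensional components of the fibres, so it has a non-zero global section. Hence $\operatorname{Gr}^{P'}_rH^*(Y)\ne0$.

Symplectic resolutions are semismall [Ka, Lemma 2.11], and they belong to models by Proposition 3.3. ∎

### 7.3 The singular character variety

**Lemma 7.4.** *If $\operatorname{Gr}^W_{w_0}{}^{\mathfrak p}\mathcal H^i(\mathbb Q_M)\neq0$, then $2i-w_0\le d$.*

*Proof.* We argue by descending induction on the dimension $e$ of the support of a simple summand. Let $x$ lie in the open stratum of that support.

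The perverse and weight filtrations give a spectral sequence converging to the stalk $(\mathbb Q_M)_x$. Its terms are
$$\mathcal H^j(\operatorname{Gr}^W_{w_0}{}^{\mathfrak p}\mathcal H^i\mathbb Q_M)_x.$$
Such a term has total degree $i+j$, and by Lemma 3.1 it has weight $w_0+j$. Define its *excess* as twice the degree minus the weight, that is, $2i-w_0+j$. Differentials raise the excess by $2$ and strictly increase $j$.

The summands with our support contribute at $j=-e$. Those with larger support contribute only at $j\le-e-2$, by the support conditions and Lemma 3.1. By induction, the latter terms have excess at most $d-e-2$.

No differential leaves a term with $j=-e$. So a non-zero such term either receives a non-zero differential, or survives to $(\mathbb Q_M)_x$ and has excess $0$. In both cases its excess is at most $d-e$. This says that $2i-w_0\le d$. ∎

**Theorem 7.5.** *$W_{2p+1}H^k(M)\subseteq P_pH^k(M)$ for all $p$ and $k$.*

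*Proof.* The subspace $P_p$ is the kernel of the graded map
$$H^k(M,\mathbb R)\to H^k(A,\tau_{>p+d/2}\,\mathcal C(\mathbb Q_M)).$$
By the proof of Lemma 7.1, the Betti weights of the target have the form $w_0+2(q-i)$ with $q\ge p+1+d/2$. By Lemma 7.4, they are at least $2p+2$. So $W_{2p+1}$ lies in the kernel. ∎

**Remark 7.6.** If $H^*(M)\to IH^*(M)$ is injective, then $P'$ and $W'$ are both concentrated in degree zero, so P=W holds on $H^*(M)$. This injectivity holds in all the cases of [FM]. Together with Corollary 6.3 and Theorem 7.3, this recovers their Main theorem.
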